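\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\mk}{\mathrm{m}}
\newcommand{\dl}{\mathrm{d}}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\covol}{covol}

\begin{document}

\title[A lower bound for $L^2$--torsion]{A lower bound for the $L^2$--torsion of free-by-cyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $-\rho^{(2)}(G_\phi)\ge r^{-A}$ for every exponentially growing outer automorphism $\phi$ of a free group of rank $r$, where $A$ is an absolute constant. Each exponentially growing stratum contributes at least this amount. No flaring hypothesis is required.
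\end{abstract}

\maketitle

\section{Introduction}

The $L^2$--torsion $\rho^{(2)}(G)$ serves as a volume for groups whose $L^2$--Betti numbers vanish; see L\"uck's book~\cite{Luck02}. The model case is the mapping torus $M$ of a surface homeomorphism, where L\"uck--Schick~\cite{LS} identified $-6\pi\rho^{(2)}(\pi_1M)$ with the total volume of the hyperbolic pieces of $M$. The $L^2$--torsion is therefore non-zero when the monodromy has a pseudo-Anosov component. By the Kazhdan--Margulis theorem it is then also bounded away from zero. This paper concerns the second property for free-by-cyclic groups.

Let $\FF$ be free of rank $r\ge2$, let $\phi=[\Phi]\in\Out(\FF)$, and put $G_\phi=\FF\rtimes_\Phi\langle t\rangle$. Represent $\phi$ by a relative train track map $f\colon\Gamma\to\Gamma$ with filtration $(\Gamma_s)$~\cite{BH}, and let $\mathcal{EG}(f)$ index the exponentially growing strata. The $s$th diagonal block of the Jacobian of $f$, multiplied by $t$, defines an operator $L_{f,s}$ over the von Neumann algebra of $G_\phi$. Its Brown measure is denoted $\mu_{L_{f,s}}$.

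Clay~\cite{Clay17} expressed $-\rho^{(2)}(G_\phi)$ as a sum over $\mathcal{EG}(f)$, bounded it from above, and conjectured that it is positive whenever $\phi$ grows exponentially. In~\cite[Theorem~1.1]{Clay21} he proved the formula~\eqref{eq:main} below, and the positivity of its terms, for maps that satisfy his chain flare condition. That argument gives no estimate for the terms. Moreover, Robinson Arrieta~\cite{RA} has shown that the condition fails on the rose for atoroidal irreducible automorphisms. We remove the hypothesis and bound each term from below independently of $\phi$.

\begin{theorem}\label{th:main}
There is an absolute constant $A$ with the following property. If $f$ is a relative train track map representing $\phi\in\Out(\FF)$, where $\FF$ has rank $r\ge2$, then
\begin{equation}\label{eq:main}
-\rho^{(2)}(G_\phi)=\sum_{s\in\mathcal{EG}(f)}\int_{1<|z|}\log|z|\,d\mu_{L_{f,s}},
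\end{equation}
and each integral is at least $r^{-A}$. In particular, $-\rho^{(2)}(G_\phi)\ge r^{-A}$ if $\phi$ is exponentially growing.
\end{theorem}

Thus in rank $r$ the $L^2$--torsion takes no value in $(-r^{-A},0)$. The analogy with $3$--manifolds suggests a bound that is also independent of $r$. We do not prove this; see Section~\ref{sec:remarks}. A related gap, for translation lengths on free splitting complexes, is due to Handel--Mosher~\cite{HM25}.

Several earlier ideas enter the proof. The closure operation of Section~\ref{sec:closed} is a version for graphs of Jaikin-Zapirain's $L^2$--closure of a subgroup~\cite{JZ}. We combine the submodularity of covolumes from Stuhler--Grayson reduction theory~\cite{Gr} with a congruence, as is done for Mahler measures by Dobrowolski~\cite{Do}. The statements of Section~\ref{sec:turns} are standard when the constants may depend on $f$~\cite{BFH97,Lu}. To control the constants we use a theorem of Espinoza--Maass on words~\cite{EM}.

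\subsection{Outline of the proof}

Each integral in~\eqref{eq:main} is the growth rate in $k$ of $\frac12\log\det(I+J_k^*J_k)$, where $J_k$ is a block of the Jacobian of $f^k$. Take a cover $Y\to\Gamma$ of large degree $N$. A graph $S$ immersed in $Y$ has a lattice of cycles, and we call its logarithmic covolume the \emph{height} of $S$. We start from a graph made of paths $f^k(e)$, whose height is at most $\frac N2\log\det(I+J_k^*J_k)$ plus a multiple of $N$ independent of $k$.

Suppose that $d$ edges of $S$ lie over some edge of $Y$. We may cut them open, or we may delete them. Changing signs across that edge is an isometry congruent to the identity modulo $2$. As a result, the two moves lower the height by at least $\frac d2\log2$ on average. Heights are non-negative, so it suffices to show that the numbers $d$ along a random sequence of moves add up to at least $r^{-A}kN$.

The danger is that $S$ folds up too early. We rule this out by following a subgraph of the pullback of $S$ under $f^j$, with $j$ decreasing. This subgraph keeps a definite dimension and a bounded density of illegal turns outside Nielsen paths. When $Y$ is an expander, this forces $S$ to have many long arcs.

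\subsection{Organization of paper}

Section~\ref{sec:prelim} proves~\eqref{eq:main} and fixes the setting. Section~\ref{sec:turns} treats illegal turns, Section~\ref{sec:closed} the moves and heights, and Section~\ref{sec:arcs} the long arcs. The random moves are analyzed in Section~\ref{sec:process}. Theorem~\ref{th:main} is deduced in Section~\ref{sec:proof}, and Section~\ref{sec:remarks} discusses the dependence on the rank.

\section{$L^2$--torsion and train tracks}\label{sec:prelim}

\subsection{The integral formula}

Put $\cM(L)=\int_{1<|z|}\log|z|\,d\mu_L$. Fix a stratum $s$. Let $J_k$ be the matrix over $\ZZ[\FF]$ by which a lift of $f^k$ acts on the $1$--chains over $\Gamma_s$ modulo those over $\Gamma_{s-1}$. Then $L_{f,s}^k$ is right multiplication by $t^kJ_k$.

\begin{proposition}\label{prop:formula}
Equation~\eqref{eq:main} holds for every filtered topological representative $f$. Moreover,
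\begin{equation}\label{eq:growth}
\cM(L_{f,s})=\lim_{k\to\infty}\frac1{2k}\log{\det}_{\FF}(I+J_k^*J_k).
\end{equation}
\end{proposition}

\begin{proof}
Write $L=L_{f,s}$. For $|\zeta|=1$, the substitution $t\mapsto\zeta t$ defines a trace-preserving automorphism taking $L$ to $\zeta L$. Hence $\mu_L$ is rotation invariant, and the formulas of Brown~\cite{Br} and Jensen give
\[
\log\det(I-L^k)=\int\log|1-z^k|\,d\mu_L=k\,\cM(L).
\]
If $f^k$ fixes the $f^k$--image of every vertex, then $-k\rho^{(2)}(G_\phi)=\sum_{s\in\mathcal{EG}(f)}\log\det(I-L_{f,s}^k)$ by~\cite[Theorems~3.2 and~3.3]{Clay21}. This proves~\eqref{eq:main}.

By Haagerup--Schultz~\cite[Theorem~8.1]{HS}, the operators $((L^*)^kL^k)^{1/2k}$ converge strongly, and the spectral measure of the limit is the image of $\mu_L$ under $z\mapsto|z|$. Since $\frac1{2k}\log(1+x^{2k})\to\log^+x$ uniformly, \eqref{eq:growth} follows.
\end{proof}

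\subsection{Train tracks}\label{subsec:tt}

Through Section~\ref{sec:process} we use the following setting. The map $f\colon\Gamma\to\Gamma$ is a homotopy equivalence that restricts to a homotopy equivalence of a subgraph $H$. Here $H$ is a possibly empty disjoint union of non-contractible roses. Edges of $H$ and their lifts are \emph{lower}. The other $n$ edges and their lifts are \emph{upper}. Collapsing the lower edges of $\widetilde\Gamma$ gives an $\FF$--tree $T$ with trivial edge stabilizers. We assume:
\begin{enumerate}
\item[(T1)] The induced map $f\colon T\to T$ is a train track map whose transition matrix is primitive, with Perron--Frobenius eigenvalue $\lambda>1$.
\item[(T2)] If every element of a finitely generated subgroup of $\FF$ has bounded translation length in $T$ under iteration, then the subgroup is cyclic or elliptic.
\end{enumerate}
Let $L_{f,H}$ and $J_k$ be the operator and matrices for the upper edges. Most of the paper is devoted to the following estimate.

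\begin{theorem}\label{th:relative}
There is an absolute constant $A_0$ such that $\cM(L_{f,H})\ge(2n)^{-A_0}$.
\end{theorem}

\emph{The letter $C$ denotes a positive integer bounded by an absolute power of $2n$. Its value may change from one occurrence to the next. It never depends otherwise on $f$.} Since $\lambda\ge2^{1/n}$, a factor $C$ can be absorbed into a factor $\lambda^C$.

Give $T$ the metric in which $f$ stretches edges by $\lambda$ and the longest edge has length $1$. All edges then have length at least $\lambda^{-n}$. We write $f_\#$ for the tightened image. Bounded cancellation, proved by factoring into folds as in~\cite[Lemma~3.1]{BFH97}, states that
\begin{equation}\label{eq:bcc}
f^j([x,y])\text{ lies in the }n\lambda^j\text{--neighborhood of }[f^j(x),f^j(y)].
\end{equation}
Legal paths extend to legal lines. Since edge stabilizers are trivial, the two directions of an illegal turn lie in different $\FF$--orbits. It follows that an illegal turn degenerates within $2n$ iterations.

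The \emph{spelling} of an edge-path in $T$ is the sequence of orbits of its oriented edges. The map $f$ induces a substitution $\sigma$ on these $2n$ letters. Replacing $f$ by $f^2$ doubles $\cM$. We may therefore assume that the letters form one class, or two classes exchanged by reversal, and that $\sigma$ is primitive on each class.

\subsection{Words}

Consider a position between two letters of a word $w$. An integer $p\ge1$ is a \emph{local period} there if $w_i=w_{i+p}$ whenever both letters exist and lie on opposite sides of the position. We use two classical facts~\cite[Chapters~1 and~8]{Lo}. By the Fine--Wilf theorem, a word of length at least $p+q$ with periods $p$ and $q$ has period $\gcd(p,q)$. By the critical factorization theorem, every word of length at least $2$ has a \emph{critical point}: a position whose least local period is the least period of the word.

A \emph{word in $\Gamma$} is a reduced path between midpoints of upper edges. Its letters are the subpaths between consecutive such midpoints, and $|w|$ counts them. Unlike a spelling, such a word records the lower edges. The \emph{$j$--tile} of an oriented upper edge $e$ is the longest word in $f^j_\#(e)$. A \emph{leaf word} is a subword of a tile.

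\begin{lemma}\label{lem:leaf}
Let $w$ be a leaf word.
\begin{enumerate}
\item If $w$ has period $p$, then $|w|\le\lambda^Cp$.
\item A $j$--tile that occurs in $w$ occurs in every subword of $w$ of length at least $\lambda^{j+C}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (2) holds because $\sigma^{4n^2}(e)$ contains every letter in the class of $e$.

For (1), let $i$ be least with $\lambda^{i-n}>p$, and suppose $|w|>\lambda^Cp$. A lift of $w$ to $T$ is then $f^i(\gamma)$ for a legal path $\gamma$. Some element $\Phi^i(a)$ shifts this lift along itself by a positive distance at most $p$. The $f^i$--images of $\gamma$ and $a\gamma$ overlap in a segment longer than $(2n+2)\lambda^i$. By~\eqref{eq:bcc}, the paths $\gamma$ and $a\gamma$ themselves overlap over its middle part. So $a$ shifts a segment along itself by a positive distance less than $\lambda^{-n}$, which is impossible.
\end{proof}

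\section{Removing illegal turns}\label{sec:turns}

This section bounds the time after which the only illegal turns in a path belong to Nielsen paths. By a \emph{Nielsen path} we mean a periodic indivisible one. This is a path in $T$ with exactly one illegal turn, its \emph{tip}, that some $f^p_\#$ carries to a translate of itself. Its two legal \emph{legs} have equal length, at most $n$ by~\eqref{eq:bcc}. In a given line, a Nielsen path is determined by its tip. The map $f_\#$ is injective on Nielsen paths, since it permutes their orbits and their stabilizers are trivial.

We use the following result.

\begin{theorem}[{Espinoza--Maass~\cite[Theorem~1.2]{EM}}]\label{th:EM}
Let $W$ be a finite set of non-empty words, and let $\langle W\rangle$ be their minimum length. There is a set $B$ of at most $122(\#W)^7$ words with the following property. If $x,x'$ are bi-infinite concatenations of words of $W$ that agree at all negative positions and differ at position $0$, then $x_{[-\langle W\rangle,0)}\in B$.
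\end{theorem}

\subsection{A single turn}

\begin{lemma}\label{lem:oneturn}
There are at most $C$ orbits of Nielsen paths. If $\alpha,\alpha'$ are legal rays leaving a vertex in different directions, then $f^C_\#(\bar\alpha\alpha')$ is legal or contains a Nielsen path.
\end{lemma}

\begin{proof}
Write $f^m(\alpha)=\tau_m\alpha_m$ and $f^m(\alpha')=\tau_m\alpha'_m$ with $\tau_m$ maximal. Call $m$ \emph{live} if $\alpha_m$ and $\alpha'_m$ form an illegal turn. The live times form an initial segment. At a live time the spellings of $\alpha_m$ and $\alpha'_m$ begin with different letters.

Put $R=n\lambda/(\lambda-1)$. The \emph{type} at a live time is the pair of spellings of the shortest initial edge-paths of $\alpha_m$ and $\alpha'_m$ of length at least $R$. Each has at most $R'\le\lambda^C$ letters. One iteration cancels length at most $n\lambda$, and $\lambda R-n\lambda=R$. So if $m+1$ is live, the type at time $m$ determines the length cancelled and the next type.

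\smallskip\noindent\emph{Step 1: for some $c\le C$, at most $C$ types occur at live times $m\ge c$, over all choices of rays.}

There is $K\le\lambda^C$ such that, if a subword $z$ of some $\sigma^j(e)$ has period $q$ and length at least $Kq$, then all words $\sigma^j(e)$ have period $q$. To see this, take $i$ least with $|\sigma^i(e)|>q$ for every $e$. A subword of length $q+1$ of any $\sigma^j(e)$ in the class of $z$ lies in the $\sigma^i$--image of a two-letter subword. All such two-letter words occur in $\sigma^C(e)$ for each $e$ in the class. Hence the subword occurs in $z$, and its first and last letters agree. The other class follows by reversal.

Choose $c_1\le C$ so that $W_1=\{\sigma^{c_1}(e)\}$ has $\langle W_1\rangle\ge4KR'$, and let $q_1$ be the maximum length in $W_1$. Choose $c_0\le C$ so that $W_0=\{\sigma^{c_0}(e)\}$ has $\langle W_0\rangle\ge2Kq_1$.

Suppose first that all $\sigma^j(e)$ have a common period $q\le q_1$. Let $t_m$ be $\lambda^{-m}$ times the length of $\tau_m$. At a live time, the first disagreement of the spellings must come within $q$ letters after the start of some $\sigma^m(e)$. Thus $0\le t_m-\nu_m\le q\lambda^{-m}$, where $\nu_m$ is the distance from the origin to a vertex of $\alpha$ or $\alpha'$. Also $\lambda^{-m-3n}\le t_{m'}-t_m\le n\lambda^{-m}$ for $m'\ge m+2n$. If $3C$ were live, then $\nu_C,\nu_{2C},\nu_{3C}$ would be distinct and less than $\lambda^{-n}$ apart. Two of them belong to the same ray, so this is impossible. Step 1 is vacuous in this case.

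Now suppose there is no such period, and let $m\ge c_0$ be live. Precede the spellings of $f^{c_0}(\alpha_{m-c_0})$ and $f^{c_0}(\alpha'_{m-c_0})$ by a common left-infinite concatenation of words of $W_0$. By Theorem~\ref{th:EM}, there are at most $C$ possibilities for the word $u$ formed by the $\langle W_0\rangle$ letters before their first disagreement. Fix $u$. It remains to bound the number of words of length $R'$ that can follow $u$ in a concatenation of words of $W_1$.

Half of $u$ lies in one word of $W_0$, so the least period of $u$ exceeds $q_1$. A given word of $W_1$ can therefore cover a critical point of $u$ in only one position, since two positions would give a local period at most $q_1$. Sort the concatenations into $2n$ groups according to this word. Within a group we may alter them before that word so that they all agree up to the end of $u$.

Suppose two members of a group first disagree after $uv$, with $|v|<R'$. By Theorem~\ref{th:EM}, there are at most $C$ possibilities for the last $\langle W_1\rangle$ letters of $uv$. These letters determine $v$, since otherwise a suffix of $u$ of length $2KR'$ would have a period less than $R'$. So the tree of continuations has at most $C$ branch points, each with at most $2n$ branches. This completes Step 1.

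\smallskip\noindent\emph{Step 2: repetition of a type gives a Nielsen path.}

If a sufficiently large time $C$ is live, the types at two times $m$ and $m+p$ agree, and the types then repeat with period $p$ while the turn stays illegal. The length $\ell$ cancelled in $p$ steps is positive. Put $a=\ell/(\lambda^p-1)\le R$. Let $P_i,P'_i$ be the initial segments of length $a$ of $\alpha_{m+ip},\alpha'_{m+ip}$. Then $f^p_\#(\bar P_iP'_i)=\bar P_{i+1}P'_{i+1}$.

The last edges of the $P_i$, which may be partial edges, lie in one orbit. Their $f^p$--images contain a whole edge, so their length is at least $\lambda^{-p-n}$. Hence, for some $i\le C$, the paths $P_i$ and $P_{i+1}$ are terminal segments of the $f^{ip}$--images of the last edges of $P_0$ and $P_1$. So $P_{i+1}=bP_i$, and likewise $P'_{i+1}=b'P'_i$, for some $b,b'\in\FF$. The initial directions of $bP'_i$ and $b'P'_i$ lie in the same gate and the same orbit. Thus $b=b'$, and $\bar P_iP'_i$ is a Nielsen path.

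Finally, every Nielsen path has an extension by legal rays whose type occurs at time $c$. The type determines the length and spelling of its legs. The preceding argument, with $p$ a common period, shows that two Nielsen paths of the same type lie in one orbit.
\end{proof}

\subsection{Several turns}

Subdivide at the endpoints of all Nielsen paths. By Lemma~\ref{lem:oneturn}, this replaces $n$ by at most $C$. It preserves our assumptions, and by Proposition~\ref{prop:formula} it does not change $\cM(L_{f,H})$. From now on these endpoints are vertices.

A path, ray or line is \emph{split} if it is a concatenation of edges and Nielsen paths with legal junctions. This property is preserved by $f_\#$. An edge-path or ray is \emph{tame} if it lies in a split line. We use the same terms for paths in graphs over $\Gamma$, according to their images in $T$.

\begin{proposition}\label{prop:tame}
If $\gamma$ is a concatenation of $M$ tame paths, then $f^j_\#(\gamma)$ is split for all $j\ge CM$.
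\end{proposition}

\begin{proof}
\emph{A line with at most $23$ illegal turns is split after $C$ iterations.} The number of illegal turns does not increase, so we may pass to a long interval of times on which it is constant. Each turn then evolves as if its adjacent legal segments were extended to legal rays. By Lemma~\ref{lem:oneturn}, it becomes the tip of a Nielsen path in those rays. Suppose that two consecutive tips are at distance $\ell$ and have legs of lengths $a,a'$. The quantity $\ell-a-a'$ is multiplied by $\lambda$ at each step. If it is negative, it is at most $-\lambda^{-n}$, and it drops below $-2n$ within $C$ steps, which is absurd. So the line is split.

Call a pair of ends of $T$ a \emph{link} if they are the ends of two tame rays with a common origin.

\emph{The line joining the two ends of a link is split after $C$ iterations.} Write it as $\mu_1\delta\mu_2$, where the $\mu_i$ are split rays and $\delta$ has at most three illegal turns, including any at its endpoints. The overlap of $f^j_\#\mu_1$ and $f^j_\#\mu_2$ has at most two tips in its interior, by the injectivity of $f_\#$ on Nielsen paths. The path $f^j_\#\delta$ has at most three illegal turns. So cancellation never reaches the ninth Nielsen path of either $\mu_i$. Replace whatever follows the tenth by a legal ray. The new line has at most $23$ illegal turns, so it becomes split, and then so does the original line.

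Now let $\gamma$ run from $x$ to $y$. Choose legal lines through $x$ and $y$, and an end of each. These two ends are joined by a chain of $M+1$ links. If two split lines share an end, their other ends form a link or coincide. So after $CM$ iterations the two chosen ends are joined by a split line or coincide. For one of the four choices of ends, this line contains the tightened image of $\gamma$. That image is therefore tame.

It can fail to be split only by beginning or ending with a proper part of a Nielsen path. The missing part contains an edge and grows by $\lambda$ at each step. So the part that is present becomes legal within $C$ further iterations.
\end{proof}

\section{Closed graphs and their heights}\label{sec:closed}

In this section we define the two moves and prove the height inequality. Fix a connected cover $Y\to\Gamma$ of degree $N$ and girth at least $g\ge3$, and let $Y_H$ be the preimage of $H$. Dimensions are von Neumann dimensions over $\Pi=\pi_1Y$. For a graph $X$ mapping to $Y$, let $\widetilde X$ be the pullback of the universal cover $\widetilde Y$.

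\subsection{Closed graphs}

A \emph{marked graph} is a finite graph $X\supseteq Y_H$ with a map $\pi\colon X\to Y$ and a set of marked vertices. The map sends edges to edges and extends the inclusion of $Y_H$, and all vertices of $Y_H$ are marked. Put
\[
\rk X=\#\{\text{edges outside }Y_H\}-\#\{\text{unmarked vertices}\}.
\]
Let $\cZ(X)$ be the space of $\ell^2$--chains on the edges of $\widetilde X$ outside $\widetilde Y_H$ whose boundary vanishes at unmarked vertices. Let $\pi_*$ denote pushforward to the upper edges of $\widetilde Y$, and let $V(X)$ be the closure of $\pi_*\cZ(X)$. We have $\dim\cZ(X)=\rk X$ if every unmarked component has non-trivial image in $\Pi$. We call $X$ \emph{admissible} if all these images are non-abelian.

Let $\cD(X)$ be the space of real functions $u$ on the vertices of $\widetilde Y$ such that $du$ is square summable, vanishes on lower edges, and is orthogonal to $V(X)$. Suppose $X$ is admissible. Each component of $\widetilde X$ is then non-amenable or has coarsely dense marked vertices. So the coboundary is bounded below on $\ell^2$--functions that vanish at marked vertices. The orthogonality condition therefore says exactly that
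\begin{equation}\label{eq:decomp}
u\circ\pi=c+v,
\end{equation}
with $c$ locally constant on $\widetilde X$, and $v$ square summable and zero at marked vertices. This decomposition is unique. Each vertex $y$ of $\widetilde X$ thus defines a functional $c_y(u)=c(y)$ on $\cD(X)$.

We call an admissible graph $X$ \emph{closed} if the following hold:
\begin{itemize}
\item distinct vertices over one vertex of $\widetilde Y$ have distinct functionals;
\item $c_y$ is evaluation at $\pi(y)$ only if $y$ is marked;
\item no two edges have the same image and the same endpoints.
\end{itemize}
A closed graph is immersed in $Y$ and has at most one marked vertex over each vertex. An admissible subgraph of a closed graph is closed. The next lemma should be compared with~\cite[Theorem~1.1 and Corollary~1.2]{JZ}.

\begin{lemma}\label{lem:closure}
An admissible graph $X$ has a closed quotient $X'$, possibly with more marked vertices, such that $V(X')=V(X)$. If $X$ is closed, then $\pi_*$ is injective on $\cZ(X)$, and so $\dim V(X)=\rk X$.
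\end{lemma}

\begin{proof}
Identify the cells of $\widetilde X$ that have the same image and the same functional, and mark $y$ whenever $c_y$ is evaluation at $\pi(y)$. This is equivariant. The decompositions~\eqref{eq:decomp} descend, so $\cD$ and $V$ are unchanged, and the quotient is closed.

Let $X$ be closed and let $a\in\cZ(X)$ satisfy $\pi_*a=0$. Fix an edge $e$ of $\widetilde Y$ with initial vertex $p$. Restrict $a$ to the edges over $e$ and over the half-tree beyond $e$, and pair the result with $d(u\circ\pi)=dv$. Summation by parts gives
\[
\sum_{\pi(x)=e}a(x)\bigl(u(p)-c_{\mathsf o(x)}(u)\bigr)=0\qquad(u\in\cD(X)),
\]
where $\mathsf o(x)$ is the initial vertex of $x$. If $\varphi$ is Lipschitz, then~\eqref{eq:decomp} shows that $\varphi\circ u\in\cD(X)$ and $c_y(\varphi\circ u)=\varphi(c_y(u))$. Choose $u$ on which the distinct functionals in the sum take distinct values, and vary $\varphi$. We find that $a(x)=0$ unless $\mathsf o(x)$ is marked. There is at most one such $x$. If $e$ is lower, this $x$ lies in $\widetilde Y_H$. If $e$ is upper, then $a(x)=\pi_*a(e)=0$.
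\end{proof}

We call this quotient $X'$ the \emph{closure} of $X$. Comparing dimensions shows that $\cZ(X)\to\cZ(X')$ has dense image.

\subsection{Marking and deleting}

A \emph{state} is a closed graph $S$ with no unmarked vertex of valence one. Orient the upper edges of $Y$ and let $e$ be one of them. The \emph{$e$--edges} of $S$ are the edges over $e$ whose terminal vertex is unmarked. Let $d=d(S,e)$ be their number. At most one edge over $e$ is not an $e$--edge. There are two moves.
\begin{itemize}
\item \emph{Marking.} Let $\hat S$ be $S$ with the terminal vertices of the $e$--edges marked. The new state $S^\mk$ is the closure of $\hat S$.
\item \emph{Deleting.} Let $\check S$ be $S$ without its $e$--edges. The new state $S^\dl$ is obtained by discarding the unmarked components of rank at most one and pruning unmarked vertices of valence one.
\end{itemize}
We call $e$ \emph{degenerate} if some unmarked component of $\check S$ is a tree. If $e$ is not degenerate, then $\rk S^\dl=\rk S-d$. Put $\delta=\rk S+d-\rk S^\mk$. By Lemma~\ref{lem:closure}, $0\le\delta\le d$. Deleting at a degenerate edge, and marking when $\delta>0$, are called \emph{exceptional} moves.

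\begin{lemma}\label{lem:exceptional}
An exceptional move lowers the number of edges by at least $g-2$.
\end{lemma}

\begin{proof}
An unmarked tree component of $\check S$ meets at least two ends of deleted edges. It gives a reduced path in $Y$ that crosses $e$ twice, so it has at least $g-2$ edges.

For marking, let $k_x$ be the drop in the number of edges over an edge $x$ of $Y$. Let $k_p$ be the drop in the number of unmarked vertices over a vertex $p$. Since $S$ is immersed, $k_x\le k_p$ when $p$ is an endpoint of $x$. Also $k_{p_0}\ge d$ for the terminal vertex $p_0$ of $e$. If fewer than $g$ edges have $k_x>0$, these edges form a forest. We can then assign to them distinct endpoints other than $p_0$. Hence $\rk S^\mk-\rk S=\sum k_p-\sum k_x\ge d$, and $\delta=0$.
\end{proof}

\subsection{Heights}

Give each edge $x$ of a marked graph outside $Y_H$ a positive integer weight $\omega(x)$. Weights add when edges are identified. Fix $\kappa$ so that the total weight over any edge of $Y$ is at most $e^{2\kappa}$. This bound is preserved by our operations.

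Choose a chain of finite index normal subgroups $\Pi_i$ of $\Pi$ with trivial intersection, contained in the kernel of $\Pi\to H_1(Y;\ZZ/2)$. Put $q_i=[\Pi:\Pi_i]$. Let $\Lambda_i(X)$ be the lattice of integral chains on $\Pi_i\backslash\widetilde X$ that satisfy the conditions defining $\cZ(X)$. Give it the quadratic form
\[
\|\pi_*a\|^2+\sum_x a(x)^2/\omega(x).
\]
The \emph{height} of $X$ is
\[
h(X)=\lim_i q_i^{-1}\log\covol\Lambda_i(X),
\]
with the limit taken along a fixed non-principal ultrafilter.

\begin{proposition}\label{prop:height}
Let $S$ be a state.
\begin{enumerate}
\item $h(S)\ge0$.
\item Let $X'$ be the closure of $X$. If $X\to X'$ is injective over the unmarked components of $X'$, then $h(X')\le h(X)+\kappa(\rk X-\rk X')$.
\item $h(S^\dl)\le h(S)+\kappa d$.
\item If $e$ is not degenerate, then $h(S^\mk)+h(S^\dl)\le2h(S)-d\log2+\kappa\delta$.
\end{enumerate}
\end{proposition}

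\begin{proof}
By L\"uck's approximation theorem~\cite{Luck94}, the ranks of the kernels and images below, divided by $q_i$, converge to the corresponding von Neumann dimensions. We also use three facts about lattices.
\begin{enumerate}
\item[(a)] If $\varphi$ does not increase norms, then $\covol\Lambda\ge\covol(\ker\varphi)\covol(\varphi\Lambda)$.
\item[(b)] A sublattice of $\ZZ^m$ has covolume at least $1$ in the standard norm. Hence a sublattice of $\Lambda_i(X)$ of rank $\ell$ has covolume at least $e^{-\kappa\ell}$.
\item[(c)] $\covol(\Lambda\cap\Lambda')\covol(\Lambda+\Lambda')\le\covol\Lambda\,\covol\Lambda'$ for sublattices of a common lattice.
\end{enumerate}

For (1), apply (a) and (b) to $\pi_*$, whose kernel has rank $o(q_i)$.

For (2), the map $\Lambda_i(X)\to\Lambda_i(X')$ does not increase norms, by Cauchy--Schwarz. Its kernel has rank $(\rk X-\rk X'+o(1))q_i$, and its image has corank $o(q_i)$. The image contains everything over the unmarked components. The rest of $\Lambda_i(X')$ is generated by paths between marked vertices whose lengths are bounded independently of $i$. So completing the image to full rank adds at most $o(q_i)$ to its logarithmic covolume.

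For (3), apply (a) and (b) to the restriction of chains to the deleted edges. This gives $h(\check S)\le h(S)+\kappa d$. The discarded components carry rank $o(q_i)$, so in the same way $h(S^\dl)\le h(\check S)$.

For (4), choose a function $\chi$ from the vertices of $\Pi_i\backslash\widetilde Y$ to $\{\pm1\}$ that changes sign exactly across the lifts of $e$. Let $D$ multiply each edge by the value of $\chi$ below its initial vertex. This is an isometric involution on chains. Put $\Lambda=\Lambda_i(S)$, and let $\varphi(a)$ be the restriction of $a\in\Lambda$ to the lifts of the $e$--edges. The boundary of $Da$ is $\pm2a(x)$ at the terminal vertex of each such lift $x$, and is zero at the other unmarked vertices. It follows that $\Lambda\cap D\Lambda=\Lambda_i(\check S)$, and that
\[
\Lambda'=\Lambda+\tfrac12(1+D)\Lambda\subseteq\Lambda_i(\hat S)
\]
contains $\Lambda+D\Lambda$ with index $2^{\operatorname{rank}\varphi(\Lambda)}$.

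As $e$ is not degenerate, $\varphi(\Lambda)$ has rank $(d-o(1))q_i$. So $\Lambda'$ has corank $o(q_i)$ in $\Lambda_i(\hat S)$, and it can be completed as in (2). Now (c) gives
\[
h(\hat S)+h(\check S)\le2h(S)-d\log2.
\]

It remains to check that (2) applies to $\hat S\to S^\mk$. Let $U'$ be the union of the unmarked components of $S^\mk$, and let $U$ be its preimage. By density, $V(U\sqcup Y_H)=V(U'\sqcup Y_H)$. So every $u\in\cD(S)$ has a decomposition~\eqref{eq:decomp} on $\widetilde U'$. Two vertices of $\widetilde U$ with the same image in $\widetilde U'$ therefore define the same functional on $\cD(S)$. Since $S$ is closed, they are equal.
\end{proof}

\section{Finding long arcs}\label{sec:arcs}

The aim of this section is Proposition~\ref{prop:arcs}, the only place where expansion is used. Fix an integer $k$. We require the following of $Y$.
\begin{enumerate}
\item[(E)] Let $a,b$ be non-commuting loops at a point of $\Gamma$ that are subwords of $j$--tiles with $j\le k$. Then every subset $P$ of the fiber over that point satisfies
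\[
\#(P\cup Pa\cup Pab)\ge\min\{1.05\,\#P,\ N/100\}.
\]
\end{enumerate}
Such covers exist with arbitrarily large girth. Indeed, $1+a+ab$ has norm $2\sqrt2$ in the regular representation~\cite{AO}. By Bordenave--Collins~\cite{BC}, its norm on the functions of mean zero on the fiber of a random cover is less than $2.9$ with probability tending to $1$. If $P$ has density $x$, then Cauchy--Schwarz shows that the union has density at least $9x/(9x+8.41)$, which gives (E). The cover is connected with probability tending to $1$. The numbers of short cycles are asymptotically independent Poisson variables~\cite{PZ}, so the girth is at least $g$ with probability bounded away from $0$.

The \emph{arcs} of a marked graph $X$ are obtained by removing the edges of $Y_H$ and cutting at the vertices that are marked or have valence at least three. If $X$ has no unmarked vertices of valence less than two and no unmarked circles, it has at most $3\rk X$ arcs.

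For any finite graph $Z$ with a map to $Y$, let $\beta(Z)$ be the dimension of the closed image of the $\ell^2$--cycles of $\widetilde Z$ in the chains on the upper edges of $\widetilde Y$. This is a homotopy invariant. It drops by at most $1$ when an edge is removed, and $\beta(Z)\le\beta(Z')$ if the map factors through $Z'$. It vanishes if the image of the fundamental group of each component is cyclic or elliptic.

\begin{proposition}\label{prop:arcs}
Let $C\le j\le k$. Let $X$ be an immersed admissible marked graph with no unmarked vertex of valence one and with $\rk X\le10^{-4}N$. Suppose that $\Xi\to X$ sends vertices to marked vertices, and edges to lifts of $f^j_\#$--images of split paths. If $\beta(\Xi)\ge10^{-5}N$, then at least $\theta N$ arcs of $X$ each contain at least $\lambda^{j-C}$ upper edges, where $\theta=10^{-11}n^{-2}$.
\end{proposition}

\begin{proof}
Call a word in $\Gamma$ a \emph{block} if its least period is at least a quarter of its length. Fix a critical point in each block. A block $w$ has the following property.
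\begin{enumerate}
\item[$(*)$] An arc contains the critical point of at most $20$ lifts of $w$ that do not lie in that arc.
\end{enumerate}
Indeed, if two lifts run along the arc in the same direction, the distance between their critical points is a local period. So it is at least $|w|/4$. The critical points in question also lie within $|w|$ of an end of the arc.

If a tile is not a block and has least period $p$, cut it into words of length $2p$ and one word of length in $[2p,4p)$. By Fine--Wilf these are blocks, of at most two kinds. Cut reversed tiles in the reversed way. The $j$--tiles are then made of at most $4n$ different blocks, each of length at least $\lambda^{j-C}$ by Lemma~\ref{lem:leaf}.

Call an arc \emph{long} if it has at least $s=\lambda^{j-C}$ upper edges, with the constant to be fixed in Step 2. Call a lift of a word \emph{exposed} if it does not lie in a long arc. Suppose that the number $\ell$ of long arcs is less than $\theta N$.

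\smallskip\noindent\emph{Step 1: some block has many exposed lifts.}

Let $x$ be the number of exposed lifts of the blocks of the $j$--tiles. The path given by an edge of $\Xi$ consists of blocks separated by gaps. A gap is a concatenation of Nielsen paths and lower edges, with at most a half-edge at each end. Legal subpaths of a gap have length at most $2n+1$.

Consider a passage of such a path through a long arc that contains one of its blocks. Call the start $y$ of the first such block, and the end of the last, \emph{attaching points}. Let $p$ be the end of the preceding block if it lies in the arc, and the start of the arc otherwise. In the first case that block is exposed. The segment $[p,y]$ lies in a gap. So $y$ is within $2n+2$ of the first point after $p$ at which a legal subpath of the arc of length $2n+2$ begins. Two lifts of one block cannot start this close together. Hence, given $p$ and the direction, there are at most $4n$ choices for $y$. There are thus at most $8n(\ell+2x)$ attaching points.

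Form a graph $U\to X$, whose vertices are points of $X$, with an edge for each of the following:
\begin{itemize}
\item each lower edge of $X$ and each lift of a Nielsen path;
\item each exposed lift of a block;
\item each segment of a long arc between consecutive attaching points;
\item each half-edge at an attaching point or at an end of an exposed lift.
\end{itemize}
The map $\Xi\to X$ factors through $U$. By (T2), the edges of the first kind form a subgraph with $\beta=0$. So $\beta(\Xi)\le60n(\ell+x)$. It follows that some block $w$ has at least $1000\,\theta N$ exposed lifts.

\smallskip\noindent\emph{Step 2: a nested sequence of words.}

Let $w'$ be the longer side of $w$, read away from the critical point. Let $q\le C$ satisfy $1.04^q\theta\ge1$. We construct subwords $u_0,\dots,u_q$ of $w'$ such that $u_0$ is a block and
\[
u_{i+1}=a_ib_iu_i,\qquad a_i\ne b_i,
\]
where $u_i$ occurs in $u_{i+1}$ exactly three times: at the start, after $a_i$, and after $a_ib_i$.

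Suppose that $u_i$ lies in an $m$--tile that occurs in $w'$. By Lemma~\ref{lem:leaf}(2), it recurs in $w'$ with gaps at most $\lambda^{m+C}$. By Lemma~\ref{lem:leaf}(1), the words from one occurrence to the next cannot all be equal throughout an $(m+C')$--tile, for a suitable $C'\le C$. This gives $u_{i+1}$ inside such a tile. We can therefore start with $u_0$ a block of a $(j-C)$--tile. Choose $s$ no larger than the length of any block of such a tile.

The loops $a_i$ and $b_i$ do not commute. Otherwise they would be positive powers of one word $z$. Then $u_i$ would occur after every copy of $z$, forcing $a_i=z=b_i$.

\smallskip\noindent\emph{Step 3: expansion.}

Let $x_i$ be the number of exposed lifts of $u_i$. By $(*)$, all but $20\ell$ exposed lifts of $w$ have their critical point in an arc that is not long. In each of these lifts take the first occurrence of $u_q$ along $w'$. It is exposed, or it is the first lift of $u_q$ in a long arc in one of the two directions. Since $X$ is immersed, these occurrences are distinct. Hence $x_q\ge1000\,\theta N-22\ell\ge900\,\theta N$.

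Each exposed lift of $u_{i+1}$ contains three lifts of $u_i$, and any one of them, with its position, determines it. Count the exposed lifts of $u_{i+1}$ that start over each point of $Y$, and apply (E) to the superlevel sets of this count. We obtain at least $\min\{1.05\,x_{i+1},N/100\}$ distinct lifts of $u_i$. Those that are not exposed are among the first two or last two lifts of $u_i$ in a long arc, in one of the two directions. So
\[
x_i\ge\min\{1.05\,x_{i+1},\ N/100\}-8\ell.
\]
By downward induction, $x_i\ge\min\{1.04\,x_{i+1},\ 0.009N\}$, and hence $x_0\ge0.009N$.

On the other hand, $|u_0|\ge s$, so an exposed lift of $u_0$ lies in no arc. By $(*)$, $x_0\le60\rk X\le0.006N$. This is a contradiction.
\end{proof}

\section{Counting the moves}\label{sec:process}

We now prove Theorem~\ref{th:relative}. Fix $k$, take $Y$ satisfying (E), and let $g\to\infty$, so that also $N\to\infty$. The constants implied by $O(\cdot)$ and $o(\cdot)$ may depend on $f$ and $k$, but not on $Y$.

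\subsection{Shadows}

Let $Y_j\to\Gamma$ be the pullback of $Y$ under $f^j$. For a state $S$, let $\overline S\to Y$ be the cover obtained by attaching trees to $S$, and put $\overline S_j=\overline S\times_YY_j$. Then $f^j$ lifts to a homotopy equivalence $\overline S_j\to\overline S$. Since $Y_H\subseteq S$, the graph $\overline S_j$ contains a canonical copy $H_j$ of the preimage of $H$ in $Y_j$.

A \emph{$j$--shadow} of $S$ is a finite subgraph $Z\subseteq\overline S_j$ that contains $H_j$, has no vertex of valence less than two, and has no circle component outside $H_j$. We define its arcs by regarding the vertices of $H_j$ as marked. We define $\beta(Z)$ using the map $Z\to\overline S\to Y$. Let $b(Z)$ be the least number of vertices needed to cut the arcs into tame paths.

There is a largest $j$--shadow, contained in the core of $\overline S_j$. Its $\ell^2$--cycles, modulo those of $H_j$, embed in $\cZ(S)$. So every shadow has at most $3\rk S$ arcs and at most $2\rk S$ branch vertices outside $H_j$.

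\begin{lemma}\label{lem:shadow}
Let $Z$ be a $j$--shadow of $S$.
\begin{enumerate}
\item For each upper edge $e$ of $Y$ there are integers $0\le m\le d$ and $\epsilon\ge0$, and $j$--shadows $Z^\mk$ of $S^\mk$ and $Z^\dl$ of $S^\dl$, such that
\begin{align*}
\beta(Z^\mk)&\ge\beta(Z)+m-\epsilon-\delta,& b(Z^\mk)&\le b(Z),\\
\beta(Z^\dl)&\ge\beta(Z)-m-\epsilon,& b(Z^\dl)&\le b(Z)+2(m+\epsilon).
\end{align*}
The average of $\epsilon$ over $e$ is at most $\lambda^{j+C}$.
\item If $0\le j'\le j-C$, then $S$ has a $j'$--shadow $Z'$ with $\beta(Z')\ge\beta(Z)$ and $b(Z')\le\frac12b(Z)+2\rk S$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Cut $Z$ into arcs of the largest $j$--shadow, and tighten their images in $\overline S$. Let $m$ be the number of $e$--edges crossed by these images, and let $m'$ be the total number of such crossings. Let $p$ be the number of preimages in $Y_j$ of the midpoint of $e$. Put $\epsilon=m'-m+p$.

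The average of $p$ is at most $\lambda^{j+n}$. Suppose that an upper edge is crossed twice. In the universal cover there are then points $y,y'$ on different arcs with the same image. The geodesic $[y,y']$ passes through an endpoint of the arc containing $y$. By~\eqref{eq:bcc}, the crossing is within $n\lambda^j$ of an end of the image of that arc. There are at most $3\rk S\le3nN$ arcs, so the average of $m'-m$ is at most $\lambda^{j+C}$.

To obtain $Z^\dl$, remove the at most $m'$ arcs whose images cross an $e$--edge, prune, and discard circles outside $H_j$. Each removal lowers $\beta$ by at most $1$ and creates at most two vertices of valence two. What remains maps, up to homotopy, into the complement of the $e$--edges. It therefore lifts through the covering $\overline{S^\dl}_j\to\overline S_j$ to a shadow of $S^\dl$.

Let $Z^\mk$ be the image of $Z$ under the covering $\overline S_j\to\overline{S^\mk}_j$. Each of its arcs lifts into an arc of $Z$, so $b$ does not increase. Choose points $y_1,\dots,y_m\in Z$ that map to the terminal vertices of the crossed $e$--edges and have at most $p$ images in $Y_j$. Those with the same image are identified in $Z^\mk$.

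Consider the $\ell^2$--chains of $\widetilde Z$ whose boundary lies on the lifts of the $y_i$ and sums to zero over each point of $\widetilde Y_j$. They give cycles of $\widetilde{Z^\mk}$. The boundary map of $\widetilde Z$ has dense image, so their boundaries span dimension at least $m-p$. The $y_i$ map to distinct newly marked vertices of $\hat S$. Hence the images of these chains in $\cZ(\hat S)$ span dimension at least $\beta(Z)+m-p$. The kernel of $\pi_*$ on $\cZ(\hat S)$ has dimension $\delta$, and the bound on $\beta(Z^\mk)$ follows.

(2) Cut the arcs of $Z$, at no more than $b(Z)/2$ points, into paths made of at most two tame paths. By Proposition~\ref{prop:tame}, their tightened images in $\overline S_{j'}$ are split. The map from $Z$ factors, up to homotopy, through the union of these images with $H_{j'}$. The arcs of this union become tame when cut at the images of the cut points and of the branch vertices of $Z$. Pruning a hair removes one such point and requires at most one new one. Prune and discard circles outside $H_{j'}$ to obtain $Z'$.
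\end{proof}

Put $\eta=\theta/7$. The \emph{size} of a sequence of moves is the sum of its numbers $d$.

\begin{lemma}\label{lem:large}
Let $S$ be a state with $\rk S\le3\cdot10^{-5}N$, and let $C\le j\le k$. Suppose that $S$ has a $j$--shadow $Z$ with $o(N)$ components, $\beta(Z)\ge10^{-5}N$ and $b(Z)\le10nN$. If $S'$ is obtained from $S$ by moves of total size at most $\eta N$, then $S'$ has at least $\lambda^{j-C}N$ upper edges.
\end{lemma}

\begin{proof}
Outside $H_j$, the graph $Z$ consists of at most $11nN$ tame pieces. By taking a maximal separated set, choose a set $Q$ of at most $\eta N$ vertices such that every piece is within $C$ pieces of $Q\cup H_j$. Collapse a forest of shortest paths to $Q\cup H_j$. This gives a graph $\Xi\simeq Z$ with vertices in $Q\cup H_j$, whose edges are lower edges or concatenations of at most $C$ tame paths. By Proposition~\ref{prop:tame}, their tightened images in $\overline S$ are $f^{j-C}_\#$--images of split paths.

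Let $X_1$ be the closure of $S\cup_{Y_H}S'$. Marking enlarges $V$, and deleting passes to a subspace of codimension at most $d$. So $\rk X_1\le\rk S'+\eta N$. Let $X\subseteq\overline X_1$ be obtained by adding the shortest paths to the images of the points of $Q$ and marking these images. Then $\rk X\le\rk S'+2\eta N\le10^{-4}N$. Proposition~\ref{prop:arcs}, applied to $\Xi\to X$, gives $7\eta N$ arcs with at least $\lambda^{j-C}$ upper edges each.

The image $X'$ of $S'$ in $X$ is a union of arcs and $Y_H$, together with marked vertices, and $\rk X'\ge\dim V(S')=\rk S'$. At most $3(\rk X-\rk X')\le6\eta N$ arcs lie outside it. So $X'$, and hence $S'$, has at least $\eta\lambda^{j-C}N$ upper edges. The factor $\eta$ can be absorbed into $\lambda^{-C}$.
\end{proof}

\subsection{The random sequence of moves}

\begin{proof}[Proof of Theorem~\ref{th:relative}]
Put $D_k=\log\det_{\FF}(I+J_k^*J_k)$.

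\smallskip\noindent\emph{The initial state.}
Since $-\chi(\Gamma,H)\ge1$, we can remove upper edges from $Y_k$ one at a time, pruning and discarding circles, to reach a subgraph $Z_0\supseteq H_k$ with
\[
\beta(Z_0)=-\chi(Z_0,H_k)=\lceil2\cdot10^{-5}N\rceil.
\]
Let $X_0$ consist of $Y_H$ and the paths $f^k_\#(x)$, for the upper edges $x$ of $Z_0$, attached as in $Z_0$. Mark one vertex in each of the $O(N/g)$ components that miss $Y_H$. Give every edge a weight equal to the largest number of edges in one of these paths. Then $\kappa=O(1)$.

The lattice $\Lambda_i(X_0)$ is the cycle lattice of a graph with at most $nNq_i$ edges, and its quadratic form is at most $\|a\|^2+\|J_ka\|^2$. In the standard norm its squared covolume counts spanning trees, so it is at most $2^{nNq_i}$. The eigenvalues of $I+J_k^*J_k$ are at least $1$ and are uniformly bounded, so the normalized logarithmic determinants on the finite covers converge to $ND_k$. Hence $h(X_0)\le\frac12ND_k+nN$.

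Let $S_0$ be the closure of $X_0$, pruned. It has $Z_0$ as a $k$--shadow, with $b(Z_0)\le nN$. Also $\rk S_0=2\cdot10^{-5}N+o(N)$. By Proposition~\ref{prop:height}(2),
\begin{equation}\label{eq:initial}
h(S_0)\le\tfrac12ND_k+nN+o(N).
\end{equation}

\smallskip\noindent\emph{The process.}
At each step choose $e$ uniformly among the $nN$ upper edges of $Y$. If $e$ is degenerate, delete. Otherwise mark or delete, each with probability $\frac12$. We have $d=O(1)$ at every step. By Lemma~\ref{lem:exceptional}, there are only $O(N/g)$ exceptional moves.

Let $K_0<K$ be integers, both at most $C$, to be chosen below. Put $k_i=k-Ki$. We run the process in phases $i=1,\dots,I$, where $I=\lfloor k/K\rfloor-1$. Phase $i$ ends when its size reaches $\eta N$ or after $\lceil\lambda^{-k_i}N\rceil$ steps, whichever happens first. By Proposition~\ref{prop:height},
\begin{equation}\label{eq:total}
\tfrac12\log2\cdot\mathbb E(\text{total size})\le h(S_0)+o(N).
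\end{equation}

There are $O(N)$ steps. By Doob's inequality, each of the finitely many martingales below, whose increments are $O(1)$, stays within $o(N)$ of its initial value with probability $1-o(1)$. We work on this event. Apart from the exceptional moves, $\rk S$ changes by $\pm d$ with equal probabilities. So $\rk S\le3\cdot10^{-5}N$ throughout.

\smallskip\noindent\emph{Every phase reaches size $\eta N$.}
Fix $i$. Starting from $Z_0$, carry a shadow through the phases $i'=0,\dots,i-1$, where phase $0$ is empty. During phase $i'$ use Lemma~\ref{lem:shadow}(1) at the level
\[
j(i')=k_{i'}-K_0(i-i').
\]
Pass from one level to the next by Lemma~\ref{lem:shadow}(2), which applies once $K_0$ and $K-K_0$ are large enough. These shadows have $O(1)$ edges over each edge of $Y_j$. Hence $\epsilon=O(1)$, and they have $O(N/g)$ components.

The sum of the numbers $\epsilon$ over these phases is at most
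\[
\sum_{i'<i}\lambda^{-k_{i'}}N\lambda^{j(i')+C}+o(N)\le N\sum_{p\ge1}\lambda^{C-K_0p}+o(N).
\]
Choose $K_0$ so that this is less than $10^{-6}N$. The terms $\pm m$ in Lemma~\ref{lem:shadow}(1) form a martingale, apart from the exceptional moves. So $\beta$ stays above $10^{-5}N$. Each phase increases $b$ by at most $N$, and each change of level halves it and adds at most $N$. So $b\le10nN$ throughout.

Lemma~\ref{lem:large} now applies at the start of phase $i$, with $j=k_i+K-K_0$. Choose $K$ so that its lower bound is at least $2nN\lambda^{k_i}$. Until the phase reaches size $\eta N$, the conditional expectation of $d$ is then at least $2\lambda^{k_i}-1\ge\lambda^{k_i}$. If this lasted for $\lceil\lambda^{-k_i}N\rceil$ steps, the size would be at least $N-o(N)$. So the phase does reach size $\eta N$.

\smallskip
The total size is therefore at least $\eta NI$ with probability $1-o(1)$. Combine~\eqref{eq:initial} and~\eqref{eq:total}, divide by $N$, and let $g\to\infty$. This gives
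\[
D_k\ge\eta\log2\,\bigl(\lfloor k/K\rfloor-1\bigr)-2n.
\]
By~\eqref{eq:growth}, $\cM(L_{f,H})\ge\eta\log2/(2K)$, and both $K$ and $1/\eta$ are at most $C$.
\end{proof}

\section{Proof of Theorem~\ref{th:main}}\label{sec:proof}

Equation~\eqref{eq:main} is part of Proposition~\ref{prop:formula}. It remains to reduce the lower bound to Theorem~\ref{th:relative}, using only a small power of $\phi$.

\begin{proof}[Proof of Theorem~\ref{th:main}]
For a $\phi$--invariant free factor system $\cF$, let $\tau(\phi,\cF)$ be the sum of $-\rho^{(2)}$ over the components of the mapping torus of $\phi|\cF$. Then $\tau(\phi^p,\cF)=p\,\tau(\phi,\cF)$. Let $\cF_s$ be the system determined by $\Gamma_s$. Brown measure is unchanged by induction from a subgroup. So~\eqref{eq:main}, applied to a power of $f$ on each non-contractible component of $\Gamma_s$ and of $\Gamma_{s-1}$, gives
\[
\cM(L_{f,s})=\tau(\phi,\cF_s)-\tau(\phi,\cF_{s-1}).
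\]
Nested invariant systems can be realized in the filtration of one relative train track map~\cite{BFH00}. Hence $\tau$ is monotone in $\cF$.

Fix $s\in\mathcal{EG}(f)$. There is an attracting lamination $\Lambda$ carried by $\cF_s$ but not by $\cF_{s-1}$~\cite{BFH00}. Since $\phi$ has at most $r$ attracting laminations~\cite{Le}, some power $\psi=\phi^p$ with $p\le r$ fixes $\Lambda$. Take the smallest free factor system that carries $\cF_{s-1}$ and $\Lambda$, and let $B$ be its component that carries $\Lambda$. Let $\cF_B$ consist of the components of $\cF_{s-1}$ that lie in $B$. Both are $\psi$--invariant. No proper free factor system of $B$ carries both $\cF_B$ and $\Lambda$.

Represent a power of $\psi|B$ by a CT whose filtration realizes $\cF_B$~\cite{FH}. By the choice of $B$, the lamination $\Lambda$ belongs to the top stratum. We use the following facts about its nonattracting subgroup system $\cA_{\rm na}$ in $B$~\cite[Part~III, Section~1]{HM20}.
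\begin{itemize}
\item It is $\psi$--invariant, and it carries exactly the conjugacy classes that are not weakly attracted to $\Lambda$.
\item It is the system of non-trivial point stabilizers of an action on an $\mathbb R$--tree with trivial arc stabilizers.
\item For a top stratum, it consists of a proper free factor system carrying the lower strata, together with at most one further cyclic subgroup.
\end{itemize}
So we can choose a maximal proper $\psi$--invariant free factor system $\cA$ of $B$ that carries $\cF_B$ and the non-cyclic components of $\cA_{\rm na}$. It does not carry $\Lambda$.

By Francaviglia--Martino~\cite[Theorem~8.24]{FM}, in the form given in~\cite[Section~4.4]{HM25}, $\psi|B$ has a train track representative with irreducible transition matrix on a minimal $B$--tree $T$. This tree has trivial edge stabilizers, vertex stabilizers given by $\cA$, and no vertices of valence two. It has $n\le3r$ orbits of edges. Attaching roses to $T/B$ gives a map $f'\colon\Gamma'\to\Gamma'$ and a subgraph $H$ as in Section~\ref{subsec:tt}.

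A generic leaf of $\Lambda$ is birecurrent and is not carried by $\cA$, so it crosses infinitely many upper edges. Hence a class attracted to $\Lambda$ has unbounded length in $T$ under iteration. Every other class is elliptic or periodic. This shows that $\lambda>1$. It also gives (T2): a finitely generated subgroup all of whose elements are carried by $\cA_{\rm na}$ fixes a point of the $\mathbb R$--tree, so it is cyclic or carried by $\cA$.

Suppose the transition matrix were not primitive. Some power of $f'$ would then preserve a proper subgraph containing $H$ and a legal loop that crosses an upper edge. That loop grows, so the subgraph would carry both $\Lambda$ and $\cF_B$. This is impossible, and (T1) holds.

Theorem~\ref{th:relative} and monotonicity now give
\[
p\,\cM(L_{f,s})\ge\tau(\psi,\{[B]\})-\tau(\psi,\cA)=\cM(L_{f',H})\ge(6r)^{-A_0}.
\]
Since $p\le r$ and $r\ge2$, we obtain $\cM(L_{f,s})\ge r^{-A}$ with $A=4A_0+1$.
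\end{proof}

\section{The dependence on the rank}\label{sec:remarks}

The exponent $A$ is effective, but we have not tried to make it small. The natural strengthening of Theorem~\ref{th:main} would replace $r^{-A}$ by a constant $c>0$. For monodromies induced by surface homeomorphisms this holds by~\cite{LS} and the Kazhdan--Margulis theorem. The Gieseking manifold shows that $c$ could be at most $v_3/6\pi\approx0.054$, where $v_3$ is the volume of the regular ideal tetrahedron.

Our argument does not give such a constant. Both the size of a phase and the number of iterations that it consumes depend on the number of edges. We leave open whether the gap is uniform in the rank.

\end{document}
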